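\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\HH}{\mathsf H}
\newcommand{\eps}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\jxi}{\langle\xi\rangle}
\newcommand{\jt}{\langle\tau\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\begin{document}

\title[Massive cubic Dirac equations on black holes]{Global solutions of massive cubic Dirac equations on black holes and on large time-dependent spacetimes}
\author{Claude}
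\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that small smooth data for massive cubic Dirac equations give
global bounded solutions outside every subextremal Kerr--Newman black
hole. The same holds on non-trapping spacetimes whose metric is a large,
time-dependent, $O(|x|^{-1})$ perturbation of the flat one. The field may
have any positive mass and any charge, and the nonlinearity is only
required to preserve the $L^2$ norm. No symmetry, null condition, spectral
hypothesis or decay estimate for the linear flow is assumed. In a region
$|x|\ge t^{1-\varsigma}$ the solution scatters to a solution of the exact
linear equation. The proof combines a quantitative absence of incoming
radiation, derived from charge conservation, with a high-frequency energy
estimate that remains valid at the photon region under perturbations that
do not decay in time.
\end{abstract}

\maketitle

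\section{Introduction}

Small-data theorems for nonlinear Dirac equations are usually deduced from
decay of the linear flow. For a massive field this approach breaks down in
the presence of a gravitating body, because the Newtonian potential binds
slow particles. A star has bound states, and a black hole is surrounded by
stably trapped timelike orbits. Nor is there a coercive energy to fall back
on. The conserved charge lies one derivative below scaling, and smooth
solutions of small charge can blow up \cite{Blowup}.

We show that linear decay is not needed for global existence. Bound
particles have bounded momentum, so the charge controls them. High
frequencies follow null geodesics, which escape to infinity, cross the
horizon, or are unstably trapped. The task is to prove that the bound part,
which may persist forever, never produces a high-frequency concentration.

\subsection{The operator class}
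Let $D_t=-i\partial_t$, and let $\alpha^1,\alpha^2,\alpha^3,\beta$ be the
Dirac matrices. On $\R\times\R^3$ consider a real one-form
$A_0dt+A_jdx^j$ and a metric
\[
 \mathbf g=-n^2dt^2+\gamma_{jk}(dx^j+X^jdt)(dx^k+X^kdt).
\]
Put $e=\gamma^{-1/2}$, use the frame formed by the unit normal and the
vectors $e_a^{\,j}\partial_j$, and multiply the spinor by
$(\det\gamma)^{1/4}$. The Dirac Hamiltonian of mass $m>0$ is then
\begin{equation}\label{eq:B}
 B=h^w+V,\qquad
 h=n\bigl(\alpha^ae_a^{\,j}(\xi_j-A_j)+m\beta\bigr)-X^j(\xi_j-A_j)-A_0,
\end{equation}
where $h^w$ is the Weyl quantization. The matrix $V(t,x)$ is linear in the
first derivatives of $n,X,e$. It is Hermitian because the Dirac current is
conserved. We allow any Hermitian $V$ obeying the bound below.

\begin{assumption}\label{ass}
The lapse $n$ and the matrix $\gamma$ are uniformly positive. For all
$i,\alpha$ and each $f\in\{n-1,X^j,\gamma_{jk}-\delta_{jk},A_0,A_j\}$,
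\[
 |\partial_t^i\partial_x^\alpha f|\le C_{i\alpha}\jx^{-1-|\alpha|-\min(i,1)},
 \qquad
 |\partial_t^i\partial_x^\alpha V|\le C_{i\alpha}\jx^{-2-|\alpha|}.
\]
The constants need not be small.
\end{assumption}

We treat two geometries, with spatial domain $\Omega$.

\smallskip\noindent
\textbf{(BH)} The metric is Kerr--Newman with parameters
$\mathfrak a^2+Q^2<M^2$, $M>0$. Let $r_-<r_+$ be the roots of
$\Delta=r^2-2Mr+\mathfrak a^2+Q^2$, and let $\Omega=\{r>r_+\}$. From the
ingoing coordinates $(t_*,r,\Theta,\varphi)$ we pass to the Kerr--Schild
coordinates
\[
 t=t_*-r,\qquad x_1+ix_2=(r+i\mathfrak a)e^{i\varphi}\sin\Theta,\qquad
 x_3=r\cos\Theta .
\]
Then $\mathbf g$ is the Minkowski metric plus
$\frac{2Mr-Q^2}{r^2+\mathfrak a^2\cos^2\Theta}\,\mathbf k\otimes\mathbf k$,
with $\mathbf k$ null and $\mathbf k(\partial_t)=1$. Fix
$r_0\in(r_-,r_+)$ and cut this term off smoothly in $r_-<r<r_0$. The
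resulting metric on $\R\times\R^3$ satisfies Assumption~\ref{ass}, as does
the cut-off Kerr--Newman potential. The slice $t=0$ crosses the future
horizon.

\smallskip\noindent
\textbf{(NT)} Here $\Omega=\R^3$, and for every $R$ there is $T$ such that
no null geodesic stays in $\{|x|\le R\}$ throughout a $t$-interval of
length $T$.

\smallskip
The Cauchy problem is
\begin{equation}\label{eq:main}
 (D_t+B)\psi=\mathcal N(\psi)\quad\text{in }[0,\infty)\times\Omega,\qquad
 \psi(0)=\psi_0 .
\end{equation}
Here $\mathcal N$ is a homogeneous cubic polynomial in $\psi$ and its
complex conjugate $\bar\psi$. Its coefficients may depend on
$(t,x)\in\R\times\R^3$ and are bounded with all derivatives. We require
\begin{equation}\label{eq:gauge}
 \operatorname{Im}\bigl(\psi^\dagger\mathcal N(\psi)\bigr)=0 .
\end{equation}
This includes the Soler model
$\mathcal N=\pm n(\det\gamma)^{-1/2}(\psi^\dagger\beta\psi)\beta\psi$, the
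Thirring model, and $\pm|\psi|^2\psi$.

\subsection{Main results}
Fix any $s_0>0$ and put
\[
 \eps=\|\psi_0\|_{H^{30}(\Omega)}+\|\jx^{s_0}\psi_0\|_{L^2(\Omega)} .
\]
Assumption~\ref{ass} and \eqref{eq:gauge} are in force throughout.

\begin{theorem}[Black holes]\label{thm:BH}
In case \textup{(BH)} there are $\eps_0,c,C>0$ such that, if
$\eps\le\eps_0$, problem \eqref{eq:main} has a unique solution
$\psi\in C([0,\infty);H^{30}(\Omega))$. For all $t\ge0$ and $x\in\Omega$,
\begin{equation}\label{eq:bounds}
 |\psi(t,x)|+|\nabla\psi(t,x)|\le C\eps\jx^{-c},\qquad
 \|\jx^{-1}\psi(t)\|_{H^{29}(\Omega)}\le C\eps .
\end{equation}
\end{theorem}

\begin{theorem}[Non-trapping spacetimes]\label{thm:NT}
The same conclusions hold in case \textup{(NT)}.
\end{theorem}

\begin{theorem}[Scattering in the wave zone]\label{thm:scat}
In both cases there is $\varsigma>0$ with the following property. For each
solution above there is a solution
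$\psi_+\in(C\cap L^\infty)([0,\infty);L^2(\Omega))$ of $(D_t+B)\psi_+=0$
such that
\[
 \lim_{t\to\infty}\|\psi(t)-\psi_+(t)\|_{L^2(|x|\ge t^{1-\varsigma})}=0 .
\]
\end{theorem}

\subsection{Examples and the scope of the conclusions}
Condition (NT) holds when the first few constants in Assumption~\ref{ass}
are small. It holds for static spherical stars without a photon sphere. It
also holds for the Minkowski metric multiplied by
$\exp(L_1\jx^{-1}+L_2\jx^{-2}\sin t)$ with arbitrary $L_1,L_2$, whose null
geodesics are straight lines. It places no restriction on $A$ or $V$.

In particular $B$ may have eigenvalues. So Theorem~\ref{thm:NT} cannot be
improved to give decay in time, even for $\mathcal N=0$. On a black hole one
may expect the bound part to be absorbed eventually. We do not prove this.
The number of derivatives has not been optimized.

\subsection*{Related work and position of the results}
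On Minkowski space, small solutions scatter in $H^s$ for $s>1$ \cite{MNO},
and in $H^1$ for the Soler model \cite{BH}. Herr and Hong \cite{HH} and Cho
\cite{Cho} study small time-dependent perturbations of the flat metric. The
latter paper is our starting point. In both, the spacetimes are synchronous
($n=1$, $X=0$), so there is no Newtonian potential, and the arguments rest on
global Strichartz estimates. Those works need far fewer derivatives than we
do, and our theorems do not contain theirs. Here the metric is large and
long range, horizons are allowed, and global Strichartz estimates are false
in general.

For linear massive fields on black holes, decay of individual Dirac modes was
proved in \cite{FKSY}. Klein--Gordon fields on spherically symmetric black
holes, and the role of stable trapping, are treated in \cite{PSV,SV}. The
nonlinear stability theorems of Hong \cite{Hong} and Tresoldi \cite{Tres}
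on Schwarzschild concern massless spinors. For massive fields, Nicolas
\cite{Nic} solved the defocusing cubic Klein--Gordon equation on Kerr by
energy estimates, Bachelot \cite{Bac} constructed global low-regularity
solutions of Dirac systems with nonlocal interactions, and Bachelot-Motet
\cite{BM} studied stationary nonlinear Dirac fields. We know of no earlier
global regularity theorem for the massive cubic Dirac equation on a black
hole, even on Schwarzschild.

Several ideas are borrowed. The metric-adapted half-wave components are
those of \cite{Cho}, with a standard correction \cite{Cor}. We use the
red-shift \cite{DR} in the microlocal form of \cite{Vasy}. The structure of
the trapped set of Kerr is known from \cite{WZ,Dy1}; we rederive what we
need. At that set we follow Dyatlov \cite{Dy2}, see also \cite{Hintz}, in
commuting with a defining function of the unstable manifold and then using
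the uncertainty principle. Monotone phase-space observables are classical in
scattering theory \cite{DG}. Decompositions into radiation and a weakly
bound part were obtained for nonlinear Schr\"odinger equations by Tao
\cite{Tao} and by Liu and Soffer \cite{LS}. There a uniform Sobolev bound is
a hypothesis, whereas here the main task is to prove one.

\subsection{Outline of the proof}
We bootstrap the assumption that $\psi$ is $O(R^{-c})$ in $L^2_tC^1_x$ on
$|x|\simeq R$, over every time interval of length $R^{1+\theta}$, for small
$c,\theta>0$. This involves no decay in time. Under this assumption the
charge bound implies that waves at distance $R$ are small unless they are
slow or nearly radially outgoing. That fact supplies the boundary condition
for an energy estimate in which frequency $N$ is followed only over distances
and times polynomial in $N$. We then recover the assumption from flat
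Strichartz estimates. Slow waves and nearly radial waves gain from
Bernstein's inequality, and the others are already small.

Section~\ref{sec:calc} contains the calculus and Section~\ref{sec:geo} the
geometry. The three steps occupy Sections~\ref{sec:in}--\ref{sec:str}, and
Section~\ref{sec:end} proves the theorems.

\section{Symbol calculus and the half-wave reduction}\label{sec:calc}

\subsection{Notation and weighted symbols}
We rescale so that $m=1$. Fix a smooth nondecreasing function $\chi$, equal
to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For dyadic $R,N\ge1$,
let $\chi_R(x)$ be a dyadic partition of unity and $\Delta_N$ the
Littlewood--Paley projections. Write $\hat x=x/|x|$ and
$\hbar=\jx^{-1}\jxi^{-1}$. The class $S(W)$ is defined by
\[
 |\partial_x^\alpha\partial_\xi^{\alpha'} a|
 \lesssim W\jx^{-|\alpha|}\jxi^{-|\alpha'|}.
\]
A \emph{weight} is a positive function $W$ with $W\in S(W)$. Symbols and
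weights may depend on $t$ and on parameters, with uniform bounds. The
Sobolev space $H(W)$ has norm
\[
 \|u\|_W^2\simeq\sum_{R,N}W(R,N)^2\|\Delta_N(\chi_Ru)\|_2^2,
\]
where $W(R,N)$ is any value of $W$ with $\jx\simeq R$, $\jxi\simeq N$. Its
dual is $H(1/W)$, and $\Op S(W_1)$ maps $H(WW_1)$ to $H(W)$. Put
$\{a,b\}=\partial_\xi a\cdot\partial_xb-\partial_xa\cdot\partial_\xi b$.
For $a\in S(W_1)$ and $b\in S(W_2)$,
\begin{equation}\label{eq:comp}
 a^wb^w-\bigl(ab+\tfrac1{2i}\{a,b\}\bigr)^w\in\Op S(W_1W_2\hbar^2).
\end{equation}
For scalar $0\le a\in S(W^2)$, the Fefferman--Phong inequality and
ellipticity give
\begin{equation}\label{eq:FP}
 \ip{a^wu}{u}\ge-C\|u\|_{W\hbar}^2,\qquad
 \ip{(W^2)^wu}{u}\ge C^{-1}\|u\|_W^2-C\|u\|_{W\hbar}^2 .
\end{equation}
See \cite[\S\S18.5--18.6]{Hor} and \cite{BC}.

For large $R$, a scalar symbol is called \emph{tame at scale $R$} if it is
supported in $\{|x|\gtrsim R^{1-\kappa},\ |\xi|\lesssim R^\kappa\}$ and its
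$S(1)$ seminorms of order $j$ are $O(R^{3\kappa j})$. Tame symbols give
uniformly bounded operators on $L^2$, by the Calder\'on--Vaillancourt theorem
after the dilation $x=R^{1/2}x'$.

We apply \eqref{eq:comp} and \eqref{eq:FP} to tame symbols only with weights
whose orders are bounded by an absolute constant. The remainder estimates
then involve a bounded number of seminorms, so they hold with a loss
$R^{J\kappa}$, where $J$ is absolute. \emph{Fix $0<\kappa\le10^{-2}$ so that
this loss is at most $R^{1/10}$.} Thus, if one factor is tame and supported
in $|x|\ge R'$, a remainder of spatial order $-j$, $j\in\{1,2\}$, is
\begin{equation}\label{eq:tame}
 O(R^{1/10}R'^{-j})
\end{equation}
as an operator on $L^2$. For composition remainders the same bound holds
from $L^2$ to $H^3$, by the frequency support.

The remaining parameters are
\begin{equation}\label{eq:par}
 \nu=\frac{\min(\kappa,s_0)}{100},\qquad c=20\nu,\qquad
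 \theta=\frac\nu5,\qquad \eta=\frac\nu3 .
\end{equation}

\subsection{Half-wave components}
The eigenvalues of $h$ are
\[
 \lambda_\sigma=\sigma n\bigl(1+\gamma^{jk}(\xi_j-A_j)(\xi_k-A_k)\bigr)^{1/2}
 -X^j(\xi_j-A_j)-A_0,\qquad\sigma=\pm .
\]
They satisfy $\lambda_+-\lambda_-\simeq\jxi$ and
$\lambda_\sigma-\sigma\jxi\in S(\jxi\jx^{-1})$. Let $\Pi_\sigma\in S(1)$ be
the eigenprojections, and put $W_0=\jxi^{-1}\jx^{-2}$.

\begin{lemma}[Decoupling]\label{lem:dec}
There are $P_\sigma\in\Pi_\sigma^w+\Op S(W_0)$ and Hermitian symbols
$V_\sigma\in S(\jx^{-2})$ such that
\[
 (D_t+\lambda_\sigma^w+V_\sigma^w)P_\sigma-P_\sigma(D_t+B)\in\Op S(W_0).
\]
In particular $P_++P_--I\in\Op S(W_0)$.
\end{lemma}

\begin{proof}
Write $\Pi=\Pi_\sigma$ and $\Pi'=I-\Pi$. Modulo $\Op S(W_0)$, the operator
$(D_t+\lambda_\sigma^w)\Pi^w-\Pi^w(D_t+B)$ has symbol
\[
 \mathfrak r=-i\partial_t\Pi
 +\tfrac1{2i}\bigl(\{\lambda_\sigma,\Pi\}-\{\Pi,h\}\bigr)-\Pi V
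 \in S(\jx^{-2}).
\]
Since $\Pi(\partial\Pi)\Pi=0$, we have
$\Pi\mathfrak r\Pi=-\frac{\lambda_\sigma-\lambda_{-\sigma}}{2i}
\Pi\{\Pi,\Pi\}\Pi-\Pi V\Pi$. This is Hermitian, because $\{\Pi,\Pi\}$ is a
sum of commutators of Hermitian matrices. Let $P_\sigma$ have symbol
$\Pi-\mathfrak r\Pi'/(\lambda_\sigma-\lambda_{-\sigma})$. As
$\lambda_\sigma-h=(\lambda_\sigma-\lambda_{-\sigma})\Pi'$, the correction
replaces $\mathfrak r$ by $\mathfrak r\Pi$. This is cancelled by the
Hermitian symbol $V_\sigma=-\mathfrak r\Pi-\Pi\mathfrak r^*\Pi'$.
\end{proof}

\section{Escape functions for the null geodesic flow}\label{sec:geo}

Put $\lambda^0_\sigma=\sigma n(\gamma^{jk}\xi_j\xi_k)^{1/2}-X^j\xi_j$. The
field $\HH=\partial_t+\{\lambda_\sigma^0,\cdot\}$ generates the null
geodesic flow $\Phi_s$, parametrized by time. With $\omega=\sigma\xi/|\xi|$,
\begin{equation}\label{eq:far}
 \HH x=\omega+O(\jx^{-1}),\qquad \HH\xi=O(|\xi|\jx^{-2}).
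\end{equation}
The reflection $\xi\mapsto-\xi$ exchanges the two signs. We take $\sigma=+$
in this section, and define all objects for $\sigma=-$ by reflection.

A \emph{homogeneous symbol} of degree $j$ is a real function $a(t,x,\xi)$,
homogeneous of degree $j$ in $\xi\neq0$, such that $a$ and $\jx\HH a$ obey
the $S(\jxi^j)$ bounds for $|\xi|\ge1$. Compactness and neighborhoods are
understood modulo dilations in $\xi$.

\begin{proposition}\label{prop:geo}
In both geometries there are a function $0\le Z_0\in C_c^\infty(\R^3)$
vanishing on $\Omega$, a constant $c_0>0$, and homogeneous symbols
$\mu\simeq|\xi|$ and $\phi=(\phi_1,\phi_2)$ of degree one, such that:
\begin{enumerate}
\item[(a)] $\mathfrak d:=Z_0-\HH\log\mu\ge0$.
\item[(b)] $\HH|\phi|^2\le(2Z_0-c_0\jx^{-1-\eta})|\phi|^2$.
\item[(c)] For every $\eps'>0$ there are a constant $C$ and a homogeneous
symbol $f$ of degree zero, supported in a bounded set of $x$ independent of
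$\eps'$, with
\[
 |f|\le\eps',\qquad \{\phi_1,f\}+C\mathfrak d\ge\jx^{-1-\eta}.
\]
\end{enumerate}
\end{proposition}

\subsection{The non-trapping case}
Assumption~\ref{ass} gives $\HH|x|=\hat x\cdot\omega+O(|x|^{-1})$ and
\begin{equation}\label{eq:convex}
 \HH^2|x|=|x|^{-1}\bigl(1-(\hat x\cdot\omega)^2\bigr)+O(|x|^{-2}).
\end{equation}
Let $\ell(s)=\chi(s/R_0)\exp(-s^{-\eta}/\eta)$, so that
$\ell'\ge s^{-1-\eta}\ell$. For large $R_0$, the symbol
$q_\infty=-\ell(|x|)\HH|x|$ satisfies
$\HH q_\infty\le-\frac12\ell(|x|)|x|^{-1-\eta}$.

For a homogeneous symbol $q_0$ of degree zero, put
\begin{equation}\label{eq:avg}
 q=\int_\R e^{-s^2}q_0\circ\Phi_s\,ds .
\end{equation}
In the frame $\jx\partial_x,|\xi|\partial_\xi$, the coefficients of
$\HH-\partial_t$ are bounded together with all their frame derivatives. So
each seminorm of $q_0\circ\Phi_s$ grows at most exponentially in $s$, and
$q$ is a homogeneous symbol. If $\HH q_0\le0$, then $\HH q\le0$, with strict
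inequality on every orbit that meets $\{\HH q_0<0\}$.

In case (NT) take $q_0=q_\infty$. The uniform escape time gives
$-\HH q\gtrsim\jx^{-1-\eta}$ everywhere. Proposition~\ref{prop:geo} then
holds with $\mu=|\xi|e^{Cq}$ for large $C$, and with $Z_0=0$, $\phi=0$,
$f=0$.

\subsection{The Kerr--Newman flow}
In $r\ge r_0$ write covectors as
$-E\,dt_*+\xi_rdr+\xi_\Theta d\Theta+L\,d\varphi$. The dual metric is a
positive multiple of $\Delta\xi_r^2-2\mathcal P\xi_r+\mathcal C$, where
\[
 \mathcal P=(r^2+\mathfrak a^2)E-\mathfrak aL,\qquad
 \mathcal C=\xi_\Theta^2+\Bigl(\frac L{\sin\Theta}-\mathfrak aE\sin\Theta\Bigr)^2 .
\]
The function $\mathcal C$ is smooth across the axis. We restrict to the cone
$E=\lambda_+^0$. There $\HH$ is a positive multiple of the Hamilton field of
this quadratic form, whose action we denote by a dot. The quantities
$E,L,\mathcal C$ and $\mu_0=(E^2+\mathcal C)^{1/2}$ are conserved. With
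$y=\Delta\xi_r-\mathcal P$ and $\mathcal R(r)=\mathcal P^2-\Delta\mathcal C$,
\begin{equation}\label{eq:radial}
 y^2=\mathcal R(r),\qquad\dot r=2y,\qquad\dot y=\mathcal R'(r),\qquad
 \dot\xi_r=-\Delta'\xi_r^2+4rE\xi_r .
\end{equation}

The set $\Lambda=\{\mu_0=0\}$ is the conormal bundle of the horizon. In
$r_0\le r<r_+$ we have $\dot r<0$, since $dr$ is timelike there. On $r=r_+$
we have $\dot r\le0$, and equality forces $\mathcal P=\mathcal C=0$, hence
$\mu_0=0$. Near $\Lambda$ we have $\xi_r>0$ and $\dot\xi_r<0$, because
$\Delta'(r_+)>0$. A decreasing cutoff function of $\mu_0^2/\xi_r^2$
therefore gives a symbol $q_\Lambda$, supported near $\Lambda$, with
\[
 0\le q_\Lambda\le1,\qquad\{q_\Lambda=1\}=\Lambda,\qquad\HH q_\Lambda\le0 .
\]
The trapped set is $K=\{r>r_+,\ y=0,\ \mathcal R'(r)=0\}$.

\begin{lemma}\label{lem:kerr}
The set $K$ is compact and invariant.
\begin{enumerate}
\item[(i)] Near $K$ there is a smooth function $z$ of degree one such that
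$y_\pm=(y\pm z)/\mu_0$ satisfy $K=\{y_+=y_-=0\}$ and
$\HH y_\pm=\pm\nu_Ky_\pm$, where $\nu_K$ is smooth and positive. Moreover
$\{y-z,y_+\}>0$ on $K$.
\item[(ii)] An orbit through $\{r>r_+\}\setminus K$ tends in the past to
infinity, to $\Lambda$ or to $K$. In the future it tends to infinity or to
$K$, or enters $r<r_+$. It does not tend to $K$ in both directions. If it
tends to $K$ in the past, then $y_-=0$ on it.
\end{enumerate}
\end{lemma}

\begin{proof}
On $K$ the quantities $r,y,\xi_r$ are constant along the flow. Hence $K$ is
invariant, avoids a neighborhood of $\Lambda$, and is bounded by
\eqref{eq:convex}. A limit point on $r=r_+$ would have $y=0$ and so lie in
$\Lambda$. Thus $K$ is compact.

Fix an orbit meeting $r>r_+$. We claim that
\begin{equation}\label{eq:quartic}
 r_1>r_+,\quad\mathcal R'(r_1)=0,\quad\mathcal R''(r_1)\le0
 \quad\Longrightarrow\quad\mathcal R>0\text{ on }(r_+,r_1].
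\end{equation}
If $E=0$, then $\mathcal C>0$ and $\mathcal R'=-\Delta'\mathcal C<0$ for
$r>r_+$, so there is no such $r_1$. If $E\ne0$, then
$\mathcal R''=12E^2r^2+\text{const}$ is negative on $(0,r_1)$. So
$\mathcal R$ is strictly increasing there, and $\mathcal R(r_+)\ge0$ proves
the claim. Two facts follow. A multiple zero of $\mathcal R$ in
$(r_+,\infty)$ has $\mathcal R''>0$. Also, $\mathcal R$ is nowhere positive
between two zeros in $(r_+,\infty)$.

(i) Near $K$, the polynomial $\mathcal R$ has a nondegenerate minimum at a
point $r_*(E,L,\mathcal C)$. Write $\mathcal R(r)=\mathcal R(r_*)+z^2$, with
$z=z(r,E,L,\mathcal C)$ smooth and $\partial_rz>0$. By \eqref{eq:radial},
$\dot z=2y\,\partial_rz$ and $\dot y=2z\,\partial_rz$. This gives the
formula for $\HH y_\pm$. On the spacetime cotangent bundle $y$ Poisson
commutes with $E,L,\mathcal C$, so there $\{y,z\}=\Delta\,\partial_rz>0$.
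Restricting to $E=\lambda_+^0$ changes this bracket by multiples of $\HH y$
and $\HH z$, which vanish on $K$.

(ii) The orbit stays in $r>r_+$ in the past, and has at most one turning
point in that region. Hence $r$ is eventually monotone in each direction. If
its limit is finite and at least $r_+$, the limit set is an invariant set on
which $r$ is constant. It therefore lies in $K$ or in $\Lambda$. Convergence
to $\Lambda$ in the future is excluded by $\HH q_\Lambda\le0$. If a limit
set lies in $K$, then $r_*$ is a double zero of $\mathcal R$, and it is the
only zero in $(r_+,\infty)$. Then $r$ is strictly monotone, which excludes a
return to $K$. If this limit is in the past, $y$ has the sign of $r-r_*$,
and so $y=z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:geo} in case \textup{(BH)}]
Let $q_b$ be a smooth function of $r$ whose derivative is positive on
$(r_0,r_+)$ and zero elsewhere. Apply \eqref{eq:avg} to
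$q_0=q_\infty+q_\Lambda+q_b$. Then $\HH q\le0$, and
$-\HH q\gtrsim\jx^{-1-\eta}$ for large $x$. By Lemma~\ref{lem:kerr}(ii),
$\HH q<0$ on $\{r>r_0\}\setminus(K\cup\Lambda)$.

Choose $\mu_1>0$ of degree one, equal to $\mu_0$ near $K$, to $\xi_r$ near
$\Lambda$, and to $|\xi|$ for large $x$. Fix $r_1\in(r_0,r_+)$. For large
$C$, the symbol $\mu=\mu_1e^{Cq}$ has $\HH\mu\le0$ in $r\ge r_1$, with
strict inequality off $K$. Take $Z_0$ large on the remaining compact region.
Then (a) holds, and
\begin{equation}\label{eq:strict}
 \mathfrak d\gtrsim\jx^{-1-\eta}\quad\text{outside any fixed neighborhood of }K.
\end{equation}

For small $\delta_1$, the set $U=\{|y_+|,|y_-|\le2\delta_1\}$ is a compact
neighborhood of $K$ in $r>r_+$. Put
\[
 \phi_1=(y-z)\,(1-\chi)(|y_+|/\delta_1)\,(1-\chi)(|y_-|/\delta_1).
\]
The cutoff in $y_+$ is nonincreasing along the flow. Hence
\[
 \HH\phi_1^2\le-2\nu_K\phi_1^2+C|\xi|^2\mathbf 1_{U'},\qquad
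 U'=U\cap\{|y_-|\ge\delta_1\}.
\]
For large $R_0$, the symbol
$q_{\rm in}=\chi(|x|/R_0)\chi(-4\hat x\cdot\omega)$ has $\HH q_{\rm in}\le0$.
Since $\HH(x\cdot\omega)=1+O(\jx^{-1})$, an orbit coming from infinity has
$\hat x\cdot\omega\to-1$ in the past. By Lemma~\ref{lem:kerr}(ii), every
orbit through $U'$ comes from infinity or from $\Lambda$. By monotonicity
and compactness, $q_1=(q_\Lambda+q_{\rm in})\circ\Phi_{-T}$ is therefore
positive on $U'$ for some $T$. It vanishes near $K$, and $\HH q_1\le0$. Put
$\phi_2=C'\mu q_1$. Then $\HH\phi_2^2\le2(Z_0-\mathfrak d)\phi_2^2$, and
\eqref{eq:strict} gives (b) for large $C'$.

Finally let $f$ be $\eps'\sin(C''y_+/\eps')$ times a fixed cutoff that
equals $1$ near $K$. By Lemma~\ref{lem:kerr}(i), $\{\phi_1,f\}\ge2$ on $K$
for large $C''$. Together with \eqref{eq:strict} this gives (c).
\end{proof}

\section{Absence of incoming radiation}\label{sec:in}

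\subsection{The bootstrap assumption}
Put $Z=(30+\nu^{-1})Z_0$. We extend the data to $\R^3$, which changes $\eps$
by a constant factor, and solve
\begin{equation}\label{eq:damped}
 (D_t+B-iZ)\psi=F:=\mathcal N(\psi)\qquad\text{on }[0,T]\times\R^3 .
\end{equation}
On $\Omega$ this is \eqref{eq:main}. By \eqref{eq:gauge} and $Z\ge0$,
\begin{equation}\label{eq:charge}
 \|\psi(t)\|_2\le\eps .
\end{equation}
Until Section~\ref{sec:end}, $\psi$ is smooth and compactly supported, and
$\eps\le1$. Let $\mathcal A_R=\{R/4\le\jx\le4R\}$ and
\[
 \mathcal M(T)=\sup\bigl\{R^c\|\psi\|_{(L^2\cap L^\infty)(I;C^1(\mathcal A_R))}:
 \ R\ge1,\ I\subset[0,T],\ |I|\le R^{1+\theta}\bigr\},
\]
where $I$ ranges over intervals. \emph{We assume
$\mathcal M(T)\le\delta\le1$.} All constants are independent of
$T,\delta,\eps$.

Define
\[
 \rho(t,x)=\jx^{-2}+\delta^{-2}\sum_R\|\psi(t)\|^2_{C^1(\mathcal A_R)}
 \Bigl(\frac R{\jx}+\frac{\jx}R\Bigr)^{-2}.
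\]
This is a weight, uniformly in $t$. For every interval $I\subset[0,T]$,
\begin{equation}\label{eq:rho}
 \rho\lesssim\jx^{-2c},\qquad
 \int_I\rho(t,x)\,dt\lesssim\jx^{-2c}\bigl(1+|I|\jx^{-1-\theta}\bigr).
\end{equation}
It follows that $g(t,x)=\int_t^Te^{-(s-t)/\jx}\rho(s,x)\,ds$ satisfies
\begin{equation}\label{eq:g}
 0\le g\in S(\jx^{-2c}),\qquad
 |\partial_tg+\rho|+|\nabla g|\lesssim\jx^{-1-2c}.
\end{equation}
Let $u_\sigma=P_\sigma\psi$. Since $|F|\lesssim\delta^2\rho|\psi|$,
Lemma~\ref{lem:dec} gives
\begin{equation}\label{eq:half}
 (D_t+\lambda_\sigma^w)u_\sigma=G_\sigma,\qquad
 \|u_\sigma\|_2+\|\rho^{-1}G_\sigma\|_2\lesssim\eps .
\end{equation}

\subsection{The propagation estimate}
The free massive flow is generated by
$\HH_0=\partial_t+\mathsf v\,\omega\cdot\nabla_x$, where
$\mathsf v=|\xi|/\jxi$. Put
\[
 d=|x|-x\cdot\omega,\qquad p=(|x|d)^{1/2}=2^{-1/2}|x|\,|\hat x-\omega| .
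\]
Thus $p$ is comparable to the distance from the origin to the backward ray
through $(x,\xi)$. We have
\begin{equation}\label{eq:free}
 \HH_0|x|=\mathsf v\Bigl(1-\frac d{|x|}\Bigr),\qquad
 \HH_0d=-\frac{\mathsf vd}{|x|},\qquad
 \HH_0\log p=-\frac{\mathsf vd}{2|x|^2}.
\end{equation}

\begin{proposition}\label{prop:in}
Let $R^{-\kappa}\le v\le R^\kappa$, $R^{-\kappa}\le\vartheta\le1$ and
$v_*=\min(v,1)$. Let $b$ be tame at scale $R$ and supported where
$|x|\simeq R$, $|\xi|\simeq v$ and $p\gtrsim\vartheta R$. Then, for
$0\le t_0\le T$,
\[
 \|b^wu_\sigma(t_0)\|_2\lesssim\eps\,\mathcal X,\qquad
 \mathcal X=\min\Bigl\{1,\ \vartheta^{-5/9}R^{-2c}v_*^{-1}(v_*+R^{-\theta})^{1/2}\Bigr\}.
\]
\end{proposition}

\begin{proof}
We may assume that $R$ is large. Put $R_1=\vartheta R$ and $\tau=t_0-t\ge0$.
Let $\chi_v(\xi)\ge0$ be a cutoff to $|\xi|\simeq v$ that equals $1$ on the
support of $b$. Choose $v_0\simeq v_*$ with $2v_0\le\mathsf v$ on the support
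of $\chi_v$. Define
\[
 a_0=\chi(Cp/R_1)\,\chi(Cf)\,\chi_v,\qquad f=\frac{d+R}{|x|+R+v_0\tau},
\]
with $C\ge2$ so large that $a_0=1$ on the support of $b$ when $\tau=0$. By
\eqref{eq:free},
\[
 \frac{d+R}{\mathsf v}\,\HH_0\log f\le-\frac d{|x|}+f\Bigl(\frac d{|x|}-\frac12\Bigr),
\]
which is nonpositive when $f\le1$. Hence $\HH_0a_0\le0$. Where $p\simeq R_1$
and $f\gtrsim1$ we have $|x|\lesssim R$, so $a_0$ is tame. It is supported
in $|x|\ge R(\tau)$, where $R(\tau)\simeq R_1$ for $v_*\tau\lesssim R$ and
$R(\tau)\simeq v_*\tau$ for larger $\tau$.

Next let $\Xi=R_1^{-2c}/v_*$, $\ell=\exp(-(R_1/|x|)^{2c})$ and
$q=\Xi^{-1}g-C_0\,\ell\,\hat x\cdot\omega$. On the support of $a_0$, the
function $q$ is bounded and
$\HH_0(\ell\,\hat x\cdot\omega)\gtrsim\Xi^{-1}|x|^{-1-2c}$. By \eqref{eq:g},
$\HH_0q\le-\Xi^{-1}\rho$ there if $C_0$ is large. So the tame symbol
$a=a_0e^q$ satisfies $\HH_0a^2\le-2\Xi^{-1}\rho a^2$.

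Let $z=a^wu_\sigma$. The bracket $\{\lambda_\sigma-\sigma\jxi,a\}$ has
spatial order $-2$. Thus \eqref{eq:half} and
\eqref{eq:comp}--\eqref{eq:tame} give
\begin{align*}
 \frac d{dt}\|z\|_2^2
 &\le-2\Xi^{-1}\|\rho^{1/2}z\|_2^2+2|\ip{a^wG_\sigma}{z}|
   +C\eps^2R^{1/10}R(\tau)^{-2}\\
 &\le\Xi\|\rho^{-1/2}a^wG_\sigma\|_2^2+C\eps^2R^{1/10}R(\tau)^{-2}\\
 &\lesssim\eps^2\,\Xi\sup_{|x|\ge R(\tau)}\rho+\eps^2R^{1/10}R(\tau)^{-2}.
\end{align*}
The last term has time integral $O(\eps^2R^{-4/5})$. A shell
$|x|\simeq R'\gtrsim R_1$ enters the supremum only for
$\tau\lesssim(R+R')/v_*$. By \eqref{eq:rho},
\[
 \int_0^{t_0}\sup_{|x|\ge R(\tau)}\rho\,dt
 \lesssim\sum_{R'\gtrsim R_1}R'^{-2c}\Bigl(1+\frac{R+R'}{v_*R'^{1+\theta}}\Bigr)
 \lesssim R_1^{-2c}\Bigl(1+\frac R{v_*R_1^{1+\theta}}\Bigr).
\]
Also $\|z(0)\|_2\lesssim\eps R_1^{-2c}$, because $2c\le s_0$. Therefore
\[
 \|z(t_0)\|_2^2\lesssim\eps^2\vartheta^{-1-\theta-4c}R^{-4c}v_*^{-2}(v_*+R^{-\theta}).
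\]
At $t=t_0$ we have $b^w=(be^{-q})^wa^w+O(R^{-9/10})$. Since
$\theta+4c\le1/9$, this and \eqref{eq:half} prove the proposition.
\end{proof}

\section{A uniform high-frequency energy estimate}\label{sec:high}

Fix $t_0\in[0,T]$, let $\tau=t_0-t\ge0$, and put
\[
 \D=\jxi^{1/\nu}+\jx+\frac\tau4,\qquad w=\frac{\jxi^{29+1/\nu}}{\D}.
\]
Let $w_0$ be the value of $w$ at $\tau=0$. The weight $w$ counts $29$
derivatives at frequency $N$, as long as $|x|$ and $\tau$ are at most
$N^{1/\nu}$.

\begin{proposition}\label{prop:high}
There is $\delta_0>0$ such that $\|\psi(t_0)\|_{w_0}\lesssim\eps$ whenever
$\delta\le\delta_0$.
\end{proposition}

In this section time integrals are over $[0,t_0]$, and
\[
 \rho_1=\rho+\jx^{-1-\eta},\qquad W=\rho_1^{1/2}w,\qquad W'=\rho_1^{-1/2}w .
\]
Lower order terms are handled by the following bound, valid for every
$\eps'>0$:
\begin{equation}\label{eq:neg}
 \int\|u\|_{w\hbar^{1/2}}^2\,dt\le\eps'\int\|u\|_W^2\,dt
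 +C_{\eps'}\sup_t\|u\|_{H^{-1}}^2 .
\end{equation}
Indeed, $\hbar\le\eps'\rho_1$ if $\jxi\ge\jx^\eta/\eps'$. Otherwise
$w^2\hbar\jxi^2\le C_{\eps'}\jt^{-2}$, because $\eta(60+2/\nu)\le1$.

\subsection{The linear estimates}
Fix $\sigma$. We multiply $\lambda_\sigma^0$, $\phi$ and $f$ by
$\chi(|\xi|)$, and modify $\mu$ in $|\xi|\le2$ so that it is smooth and
positive. The inequalities of Proposition~\ref{prop:geo} then acquire errors
$O(\hbar)$ supported in $|\xi|\le2$. We can write
\[
 \mathcal L_\sigma:=D_t+\lambda_\sigma^w+V_\sigma^w-iZ
 =D_t+(\lambda_\sigma^0)^w+\widetilde V^w-iZ,
\]
with $\widetilde V\in S(\jxi^{-1}+\jx^{-1})$ Hermitian. Define
\[
 \zeta=\chi\Bigl(\frac{\jx\jxi}{2\D}\Bigr)\chi(4-4\hat x\cdot\omega)\in S(1),
 \qquad\mathfrak b=w\jxi\D^{-1/2}\zeta .
\]
On the support of $\zeta$ we have $2\le\jxi\le\D^\nu$, $\jx\ge\D^{1-\nu}$ and
$p\ge|x|/2$. Hence $\jt^{1/2+\nu}\mathfrak b\in S(\jx^{32\nu})$. Decompose
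this symbol dyadically in $x$ and $\xi$, and apply
Proposition~\ref{prop:in} with $\vartheta=1$. Since $32\nu<2c$, the pieces
are summable, and
\begin{equation}\label{eq:incoming}
 \int\|\mathfrak b^wu_\sigma\|_2^2\,dt\lesssim\eps^2 .
\end{equation}

\begin{lemma}\label{lem:lin}
Let $\mathcal L_\sigma u=G$, with $u\in C^1([0,t_0];\mathcal S)$. Put
\begin{gather*}
 \mathcal E_0=\int\|u\|_W^2\,dt,\qquad\mathcal E_1=\int\|\phi^wu\|_W^2\,dt,\\
 \mathcal I=\|u(0)\|_{H^{30}}^2+\sup_t\|u\|_2^2+\int\|\mathfrak b^wu\|_2^2\,dt .
\end{gather*}
Then, for every $\eps'>0$,
\begin{align}
 \mathcal E_1&\le C\Bigl(\mathcal I+\mathcal E_0+\int\|\phi^wG\|_{W'}^2\,dt\Bigr),
 \label{eq:E1}\\
 \|u(t_0)\|_{w_0}^2+\mathcal E_0
 &\le\eps'\mathcal E_1+C_{\eps'}\Bigl(\mathcal I+\int\|G\|_{W'}^2\,dt\Bigr).
 \label{eq:E0}
\end{align}
\end{lemma}

\begin{proof}
Let $\tilde w\simeq w$ and $\tilde\D\simeq\D$ be obtained by replacing $\jxi$
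with $\mu$. Then
\[
 \HH\log\tilde w=k\,\HH\log\mu+\frac{1/4-\HH\jx}{\tilde\D},\qquad
 29\le k(t,x,\xi)\le29+\nu^{-1}.
\]
The last fraction is at most $C\hbar$ if $\jx\jxi\le4\D$. By \eqref{eq:far}
the same is true if $\hat x\cdot\omega\ge1/2$. In the remaining region
$\zeta=1$. Therefore
\[
 \HH\log\tilde w-Z\le-\mathfrak d-Z_0+C\hbar+C\D^{-1}\zeta^2 .
\]
By \eqref{eq:g}, $\HH g\le-\rho_1+C_1\jx^{-1-\eta}$. For $C_0\ge1$, the
symbol $a=(C_0+g)\tilde w^2$ thus satisfies
\begin{equation}\label{eq:a}
 \HH a-2Za\le\tilde w^2\bigl(-\rho_1+C_1\jx^{-1-\eta}-2C_0\mathfrak d\bigr)
 -2Z_0a+CC_0w^2(\hbar+\D^{-1}\zeta^2).
\end{equation}
Since $a$ is scalar and $\widetilde V$ is Hermitian,
\begin{equation}\label{eq:ddt}
 \frac d{dt}\ip{a^wu}{u}=\ip{(\HH a-2Za)^wu}{u}
 +2\operatorname{Re}\ip{ia^wG}{u}+O\bigl(\|u\|_{w\hbar^{1/2}}^2\bigr).
\end{equation}
At the endpoints we use $w\le\jxi^{29}$, and the following consequence of
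\eqref{eq:FP}, in which $c_1>0$ is independent of $C_0$:
\[
 \ip{a^wu}{u}\ge c_1\|u\|_w^2-C\|u\|_{H^{-1}}^2 .
\]

\emph{Proof of \eqref{eq:E1}.} Fix $C_0\ge C_1/c_0$. The vector $z=\phi^wu$
solves
\[
 \mathcal L_\sigma z=-i(\HH\phi)^wu+\phi^wG+Eu,\qquad E\in\Op S(\hbar+\jx^{-2}).
\]
In a product of real scalar symbols the first-order terms of \eqref{eq:comp}
are imaginary. Hence, for real $a'\in S(w^2)$ and $\phi',\phi''\in S(\jxi)$,
\begin{equation}\label{eq:triple}
 \operatorname{Re}\ip{a'^w\phi'^wu}{\phi''^wu}=\ip{(a'\phi'\phi'')^wu}{u}
 +O\bigl(\|u\|_{w/\jx}^2\bigr).
\end{equation}
Note that $w/\jx\le W$. Apply \eqref{eq:ddt} to $z$. By \eqref{eq:triple},
its first term and the term containing $\HH\phi$ combine into a quadratic
form in $u$ with symbol
\[
 \HH(a|\phi|^2)-2Za|\phi|^2
 \le-\rho_1\tilde w^2|\phi|^2+Cw^2\hbar(1+|\phi|^2)+C\mathfrak b^2 .
\]
Here we used \eqref{eq:a} and Proposition~\ref{prop:geo}(a),(b). Both sides
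belong to $S(w^2\jxi^2)$, so \eqref{eq:FP} applies with error
$O(\|u\|_{w/\jx}^2)$. Using \eqref{eq:triple} again, and Cauchy--Schwarz for
$\phi^wG$ and $Eu$, we obtain
\[
 \frac d{dt}\ip{a^wz}{z}+c_2\|z\|_W^2\lesssim\|u\|_W^2+\|\phi^wG\|_{W'}^2
 +\|\mathfrak b^wu\|_2^2+\|u\|_{w\hbar^{1/2}}^2+\|z\|_{w\hbar^{1/2}}^2
\]
with $c_2>0$. Integrate, and apply \eqref{eq:neg} to $u$ and $z$.

\emph{Proof of \eqref{eq:E0}.} Take $f$ from Proposition~\ref{prop:geo}(c).
For $C_0$ large depending on $\eps'$, \eqref{eq:a} gives
\[
 \HH a-2Za\le-\rho_1\tilde w^2+C_1\tilde w^2\{\phi_1,f\}
 +C_{\eps'}(w^2\hbar+\mathfrak b^2),
\]
and both sides belong to $S(w^2)$. Let $u'=\tilde w^wu$. Up to
$C_{\eps'}\|u\|_{w\hbar^{1/2}}^2$, the quadratic form of
$\tilde w^2\{\phi_1,f\}$ equals
\[
 \ip{i[\phi_1^w,f^w]u'}{u'}\le2\|\rho_1^{1/2}\phi_1^wu'\|_2\,\|\rho_1^{-1/2}f^wu'\|_2 .
\]
The first factor is at most $C(\|\phi^wu\|_W+\|u\|_W)$. Since $f$ lives in a
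fixed bounded set, $\rho_1^{-1}f^2\le C\eps'^2\rho_1$. By \eqref{eq:FP}, the
second factor is at most $C\eps'\|u\|_W+C_{\eps'}\|u\|_{w\hbar^{1/2}}$. These
constants $C$ do not depend on $\eps'$. Thus \eqref{eq:ddt} and
\eqref{eq:FP} yield
\[
 \frac d{dt}\ip{a^wu}{u}+c_2\|u\|_W^2
 \le C\eps'\bigl(\|\phi^wu\|_W^2+\|u\|_W^2\bigr)
 +C_{\eps'}\bigl(\|G\|_{W'}^2+\|\mathfrak b^wu\|_2^2+\|u\|_{w\hbar^{1/2}}^2\bigr),
\]
with $c_2>0$ independent of $\eps'$. Integrate, use \eqref{eq:neg} with a
sufficiently small parameter, and rename $\eps'$.
\end{proof}

\subsection{The cubic term}

\begin{lemma}\label{lem:cubic}
Let $W_1$ be $w$ or $W$. Let $\mathcal B=b_0^w+b_1^wD_t$, with scalar symbols
$b_0\in S(\jxi)$ and $b_1\in S(1)$. At each time,
\begin{align*}
 \|F\|_{W_1/\rho}+\|\partial_tF\|_{W_1/(\rho\jxi)}&\lesssim\delta^2\|\psi\|_{W_1},\\
 \|\mathcal BF\|_{W_1/\rho}&\lesssim\delta^2\bigl(\|\psi\|_{W_1}
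 +\|\mathcal B\psi\|_{W_1}+\|\mathcal B\bar\psi\|_{W_1}\bigr).
\end{align*}
\end{lemma}

\begin{proof}
Let $Y_R$ have the norm
\[
 \inf\bigl\{\|u'\|_{H^{29}}+(R+\tau)^{-1}\|u''\|_{H^{29+1/\nu}}:\ u=u'+u''\bigr\}.
\]
The norms of $H(W_1)$ and $H(W_1/\rho)$ are weighted $\ell^2$ sums of
$\|\chi_Ru\|_{Y_R}$. The commutator of $\mathcal B$ with a cutoff to
$\jx\simeq R$ has one order less. Its symbols decay faster than any power of
$R/\jx+\jx/R$, so these commutators are square summable in $R$. It therefore
suffices to estimate $\chi_RF$ in $Y_R$, with a factor $\delta^2\rho(t,R)$.
We use that a linear operator bounded on every $H^s$, $s>0$, is bounded on
$Y_R$ uniformly in $R$ and $\tau$.

The function $\chi_RF$ is a sum of products $f_1f_2f_3$, with smooth bounded
coefficients that commute with $\mathcal B$ to leading order. Each $f_j$ is a
component of $\psi$ or $\bar\psi$, cut off to $\mathcal A_R$. By the
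definition of $\rho$ and by \eqref{eq:damped},
\[
 \|f_j\|_{C^1}^2+\|\partial_tf_j\|_\infty^2\lesssim\delta^2\rho(t,R).
\]
Ordering the frequencies, write $f_1f_2f_3=\sum_j\sum_Ng_{j,N}\Delta_Nf_j$.
Here $g_{j,N}$ is the product of the other two factors, each truncated to
frequencies $\le N$ or $<N$. Let $g_j$ be their untruncated product, and let
$T_j=\sum_N(\Delta_{\le N/8}g_j)\Delta_N$ be the paraproduct. Then
\[
 N\|g_{j,N}-\Delta_{\le N/8}g_j\|_\infty+\|\partial_tg_{j,N}\|_\infty
 \lesssim\delta^2\rho(t,R).
\]
Each summand has Fourier support in $|\xi|\lesssim N$. It follows that
\[
 f_1f_2f_3=\sum_j(T_j+K_j)f_j,\qquad
 \partial_t(f_1f_2f_3)=\sum_j\bigl((T_j+K_j)\partial_tf_j+K_j'f_j\bigr),
\]
where $T_j,K_j':H^s\to H^s$ and $K_j:H^{s-1}\to H^s$ are linear, with norms
$O(\delta^2\rho(t,R))$ for each $s>0$. The same bound holds for
$[b_0^w,T_j]:H^s\to H^s$ and $[b_1^w,T_j]:H^{s-1}\to H^s$, by the
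paradifferential calculus with Lipschitz coefficients \cite{Bony,Met}.

Hence $\mathcal B(f_1f_2f_3)$ equals $\sum_jT_j\mathcal Bf_j$ plus operators
of norm $O(\delta^2\rho(t,R))$ on $Y_R$ applied to $f_j$ and to
$\langle D\rangle^{-1}\partial_tf_j$. The first decomposition gives the bound
for $F$. The equation then gives
$\|\partial_t\psi\|_{W_1/\jxi}\lesssim\|\psi\|_{W_1}$, and the other bounds
follow.
\end{proof}

The symbol $\phi=\phi_\sigma$ depends on the branch, while $F$ mixes the
branches. A normal form removes this mismatch.

\begin{proof}[Proof of Proposition~\ref{prop:high}]
Let $s_\sigma=(\lambda_{-\sigma}-\lambda_\sigma)^{-1}\in S(\jxi^{-1})$ and
\[
 \tilde u_\sigma=P_\sigma(\psi+s_\sigma^wF),\qquad
 \mathcal T_\sigma=s_\sigma^wD_t+(s_\sigma\lambda_{-\sigma})^w .
\]
The operator $\mathcal T_\sigma$ is scalar. Lemma~\ref{lem:dec} and the
identity $1+s_\sigma\lambda_\sigma=s_\sigma\lambda_{-\sigma}$ give
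\[
 \tilde G_\sigma:=\mathcal L_\sigma\tilde u_\sigma
 \in P_\sigma\mathcal T_\sigma F+\Op S(\jxi^{-1})F+\Op S(W_0)\psi .
\]
We have $s_\sigma(\lambda_{-\sigma}-h)=\Pi_\sigma$ and
$\lambda_\sigma(x,-\xi)+\lambda_{-\sigma}(x,\xi)\in S(1)$. By
\eqref{eq:damped}, therefore,
\[
 \mathcal T_\sigma\psi\equiv\tilde u_\sigma,\qquad
 \overline{\mathcal T_\sigma\bar\psi}\equiv\tilde u_{-\sigma}
\]
modulo operators in $\Op S(\jxi^{-1})$ applied to $\psi$ and $F$. Also
$\phi_\sigma(x,-\xi)=\phi_{-\sigma}(x,\xi)$, so that
$\overline{\phi_\sigma^w\bar u}=\phi_{-\sigma}^wu$. Apply
Lemma~\ref{lem:cubic} with $\mathcal B=\phi_\sigma^w\mathcal T_\sigma$. Since
$W'\le W/\rho$ and $[\phi_\sigma^w,P_\sigma]\in\Op S(1)$,
\begin{align*}
 \|\tilde G_\sigma\|_{W'}&\lesssim\delta^2\|\psi\|_W+\|\psi\|_{w\hbar},\\
 \|\phi_\sigma^w\tilde G_\sigma\|_{W'}&\lesssim\|\psi\|_W
 +\delta^2\sum_\pm\|\phi_\pm^w\tilde u_\pm\|_W .
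\end{align*}

Now apply Lemma~\ref{lem:lin} to $\tilde u_\pm$, and let
$\mathcal E_0,\mathcal E_1,\mathcal I$ denote the sums over both signs. We
have $\mathcal I\lesssim\eps^2$, by \eqref{eq:charge}, \eqref{eq:incoming}
and $\|\jx^{2c}F\|_2\lesssim\eps$. For small $\delta$ and $W_1\in\{w,W\}$,
\begin{equation}\label{eq:recover}
 \|\psi\|_{W_1}\lesssim\sum_\pm\|\tilde u_\pm\|_{W_1}+\|\psi\|_{W_1\hbar}.
\end{equation}
With \eqref{eq:neg} this gives $\int\|\psi\|_W^2\,dt\lesssim\mathcal E_0+\eps^2$.
Then \eqref{eq:E1} gives $\mathcal E_1\lesssim\mathcal E_0+\eps^2$ for small
$\delta$, and \eqref{eq:E0} becomes
\[
 \sum_\pm\|\tilde u_\pm(t_0)\|_{w_0}^2+\mathcal E_0
 \le(C\eps'+C_{\eps'}\delta^4)\mathcal E_0
 +C_{\eps'}\Bigl(\eps^2+\int\|\psi\|_{w\hbar}^2\,dt\Bigr).
\]
Choose $\eps'$ small, then $\delta_0$ small, and use \eqref{eq:neg} on the
last integral. The left side is then $O(\eps^2)$. Finally use
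\eqref{eq:recover} at $t=t_0$, together with \eqref{eq:charge} and
$w_0\hbar\le\eps'w_0+C_{\eps'}$.
\end{proof}

\section{Strichartz estimates on distant shells}\label{sec:str}

We use the endpoint estimate for the flat Klein--Gordon equation
\cite{KT,MNO}. Together with Sobolev embedding it gives, for $t_1\in I$,
\begin{equation}\label{eq:KG}
 \|y\|_{(L^2\cap L^\infty)(I;L^6)}\lesssim\|y(t_1)\|_{H^1}
 +\|(D_t\pm\langle D\rangle)y\|_{L^1(I;H^1)} .
\end{equation}
The same holds with the flat Dirac operator $B_0$ in place of
$\pm\langle D\rangle$.

\begin{proposition}\label{prop:str}
If $\delta\le\delta_0$, then $\mathcal M(T)\lesssim\eps$.
\end{proposition}

\begin{proof}
Fix $R$ and an interval $I$ with $|I|\le R^{1+\theta}$. Let $\|\cdot\|_*$ be
the norm of $(L^2\cap L^\infty)(I;C^1)$. Let $\tilde\chi(x)$ be a cutoff to
$\jx\simeq R$ that equals $1$ on $\mathcal A_R$. We must show that
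$\|\tilde\chi\psi\|_*\lesssim\eps R^{-20\nu}$. For bounded $R$ this follows
from Proposition~\ref{prop:high}, so let $R$ be large.

\emph{High frequencies.} By Proposition~\ref{prop:high} and
Lemma~\ref{lem:cubic}, the function $(D_t+B_0)(\tilde\chi\psi)$ has norm
$O(\eps(R^{-1}+\rho(t,R)))$ in $H(w_0/\jxi)$. For $|x|\simeq R$ and
$|\xi|\gtrsim R^\nu$ we have $w_0\simeq\jxi^{29}$. Apply \eqref{eq:KG} with
two more derivatives, and use $W^{2,6}\subset C^1$. This gives
\[
 \|\Delta_{>R^\nu}(\tilde\chi\psi)\|_*\lesssim\eps R^{\theta-25\nu}\le\eps R^{-20\nu}.
\]

\emph{Decomposition of the remaining part.} Errors of size $\eps R^{-9/10}$
in $L^\infty_tH^3$ contribute $O(\eps R^{-1/3})$ to $\|\cdot\|_*$, and we
discard them. Modulo such an error, $\Delta_{\le R^\nu}(\tilde\chi\psi)$ is a
sum of $O(\log^2R)$ terms $b^wu_\sigma$. Each $b$ is the product of
$\tilde\chi$ and dyadic cutoffs to
\[
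 |\xi|\simeq v,\quad p\simeq\vartheta R,\qquad
 R^{-\kappa}\le v\lesssim R^\nu,\quad R^{-\kappa}\le\vartheta\le1 .
\]
There are two kinds of extreme pieces. For the smallest $v$ we use the whole
ball $|\xi|\lesssim R^{-\kappa}$, with no cutoff in $p$, and set
$\vartheta=1$. For the smallest $\vartheta$ we use the whole region
$p\lesssim R^{1-\kappa}$. For these pieces set $\mathcal X=1$, and otherwise
let $\mathcal X$ be as in Proposition~\ref{prop:in}. In all cases
\begin{equation}\label{eq:piece}
 \|b'^wu_\sigma\|_{H^1}\lesssim\langle v\rangle\eps\mathcal X
 \quad\text{for every tame $b'$ with }\operatorname{supp}b'\subset\operatorname{supp}b .
\end{equation}

\emph{Removal of the Newtonian potential.} Fix $t_1\in I$ and put
\[
 \Gamma(t,x)=\int_{t_1}^t\bigl(\lambda_\sigma(s,x,0)-\sigma\bigr)\,ds .
\]
For $t\in I$ and $|x|\simeq R$ we have
$|\partial_x^\alpha\Gamma|\lesssim R^{\theta-|\alpha|}$, so $e^{i\Gamma}b$ is
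tame. The function $y=(e^{i\Gamma}b)^wu_\sigma$ solves
\begin{gather*}
 (D_t+\sigma\langle D\rangle)y=(e^{i\Gamma}b_1)^wu_\sigma+(e^{i\Gamma}b)^wG_\sigma
 +O_{H^1}(\eps R^{-19/10}),\\
 b_1=\bigl(\partial_t\Gamma+\sigma\jxi-\lambda_\sigma\bigr)b
 +\mathsf v(\omega\cdot\nabla\Gamma)b-i\HH_0b .
\end{gather*}
The first bracket belongs to $S(\jxi\jx^{-1})$ and vanishes at $\xi=0$. By
\eqref{eq:free}, $\HH_0b$ is $v/R$ times a tame symbol. Hence $b_1$ is
$vR^{\theta-1}$ times a tame symbol. The term containing $G_\sigma$ is
$O(\langle v\rangle\eps\rho(t,R))$ in $H^1$, and
$\int_I\rho(t,R)\,dt\lesssim R^{-2c}\le\mathcal X$. So \eqref{eq:KG} and
\eqref{eq:piece} give
\[
 \|y\|_{(L^2\cap L^\infty)(I;L^6)}\lesssim\eps\langle v\rangle(1+vR^{2\theta})\mathcal X .
\]

\emph{Bernstein's inequality.} Let $\tilde b$ be a cutoff to $|x|\simeq R$,
$|\xi|\simeq v$, $|\omega-\hat x|\lesssim\vartheta$ that equals $1$ on the
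support of $b$. For the smallest $v$, use a ball in $\xi$. Up to a discarded
error, $b^wu_\sigma=e^{-i\Gamma}\tilde b(x,D)y$, in the standard
quantization. For each $x$, the functions $\tilde b(x,\cdot)$ and
$\nabla_x\tilde b(x,\cdot)$ are bump functions adapted to a box of size
$v\times\vartheta v\times\vartheta v$. Their inverse Fourier transforms have
$L^{6/5}$ norm $O(\vartheta^{1/3}v^{1/2})$. Consequently
\[
 \|b^wu_\sigma\|_*\lesssim\eps\,\langle v\rangle^2v^{1/2}(1+vR^{2\theta})\,
 \vartheta^{1/3}\mathcal X .
\]

\emph{Summation.} The extreme pieces are $O(\eps R^{4\nu-\kappa/3})$, and
$\kappa\ge100\nu$. For the others we use $\min(1,s)\le s^{1/2}$ or
$\min(1,s)\le s^{3/5}$.
\begin{itemize}
\item If $v\le R^{-2\theta}$, then
$\mathcal X\lesssim\vartheta^{-5/18}v^{-1/2}R^{-c-\theta/4}$. The piece is
$O(\eps R^{-c-\nu/20})$.
\item If $v\ge R^{-2\theta}$, then
$\mathcal X\lesssim\vartheta^{-1/3}v_*^{-3/5}R^{-6c/5}$. The piece is
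$O(\eps\langle v\rangle^{7/2}R^{2\theta-6c/5})$, which is
$O(\eps R^{-c-\nu/10})$ by \eqref{eq:par}.
\end{itemize}
Summing the $O(\log^2R)$ pieces proves the proposition.
\end{proof}

\section{Global existence and scattering}\label{sec:end}

\begin{proof}[Proof of Theorems~\ref{thm:BH} and~\ref{thm:NT}]
Equation \eqref{eq:damped} is a semilinear symmetric hyperbolic system. It is
locally well posed in $H^{30}$, it preserves $C_c^\infty$, and its solutions
continue as long as they stay bounded.

For $C_c^\infty$ data, $\mathcal M(T)$ is continuous in $T$. Interpolation
between $H^{30}$ and the weighted $L^2$ norm gives
$\mathcal M(0)\lesssim\eps$. By Proposition~\ref{prop:str},
$\mathcal M(T)\le\delta_0$ implies $\mathcal M(T)\le C\eps$. For small
$\eps$ the solution is therefore global, and
\begin{equation}\label{eq:final}
 \sup_T\mathcal M(T)+\sup_t\|\psi(t)\|_{w_0}\lesssim\eps .
\end{equation}
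For general data, approximate by $C_c^\infty$ data. By continuous dependence,
\eqref{eq:final} holds on the maximal interval of existence, which is
therefore $[0,\infty)$. Since $w_0\gtrsim\jxi^{29}\jx^{-1}$, restriction to
$\Omega$ gives a solution of \eqref{eq:main} satisfying \eqref{eq:bounds}.

Uniqueness follows from the $L^2(\Omega)$ estimate for the difference of two
solutions. In case (BH) the boundary term has the favorable sign, because the
Dirac current is future causal and the boundary is the future event horizon.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scat}]
By \eqref{eq:final}, the estimates of Section~\ref{sec:in} hold on
$[0,\infty)$. They use only \eqref{eq:half}, so they apply to $H^{30}$
solutions. Let $U(t,s)$ be the unitary propagator of $D_t+B$ on $L^2(\R^3)$.
Put $\varsigma=\theta/4$. For large $t$ define
\[
 b_\sigma=\chi\Bigl(\frac{x\cdot\omega}{t^{1-3\varsigma}}\Bigr)\,
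 \chi(t^{2\varsigma}|\xi|)\,(1-\chi)(t^{-2\nu}|\xi|)\,
 (1-\chi)\Bigl(\frac{|x|}{t^{1+\varsigma}}\Bigr).
\]
This symbol is tame at scale $t$. Each factor is nondecreasing along $\HH_0$
on the support of the others. For the first factor the reason is that
$\mathsf v\gtrsim t^{-2\varsigma}\gg t^{-3\varsigma}$. By \eqref{eq:FP} and
\eqref{eq:tame}, $\mathcal Q=(\HH_0b_\sigma)^w+t^{-3/2}\ge0$ for large $t$.

Let each of $u,u'$ be either $u_\sigma$ or $P_\sigma U(t,0)f$ with
$\|f\|_2\le1$. Both kinds satisfy \eqref{eq:half} with $\eps$ replaced by
$1$. Hence
\[
 \frac d{dt}\ip{b_\sigma^wu}{u'}=\ip{\mathcal Qu}{u'}
 +O\Bigl(t^{-3/2}+\sup_{|x|\ge t^{1-3\varsigma}}\rho\Bigr).
\]
The error is integrable by \eqref{eq:rho}, since
$(1-3\varsigma)(1+\theta)\ge1$. Taking $u=u'$ shows that
$\int^\infty\ip{\mathcal Qu}{u}\,dt\lesssim1$ for both kinds. Now take
$u=u_\sigma$ and $u'=P_\sigma U(t,0)f$. Apply Cauchy--Schwarz to the form
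$\mathcal Q$ and take the supremum over $f$. This shows that
\[
 f_+=\lim_{t\to\infty}U(0,t)\sum_\sigma P_\sigma^*b_\sigma^wu_\sigma(t)
\]
exists in $L^2$. Let $\psi_+$ be the restriction of $U(t,0)f_+$ to $\Omega$.

Put $j=\chi(2|x|/t^{1-\varsigma})$. Since
$\sum_\sigma P_\sigma^*P_\sigma-I\in\Op S(\hbar)$, it remains to prove that
$(j(1-b_\sigma))^wu_\sigma(t)\to0$ in $L^2$. Expanding $1-b_\sigma$
telescopically gives four regions.
\begin{enumerate}
\item The region $|x|\ge t^{1+\varsigma}$ contributes $o(1)$, by finite speed
of propagation.
\item In the region $|x|\le2t^{1+\varsigma}$, $|\xi|\ge t^{2\nu}$ we have
$w_0\simeq\jxi^{29}$. It contributes $o(1)$ by \eqref{eq:final}.
\item For the region $|\xi|\le2t^{-2\varsigma}$, freeze $t$ in
$b'=j\cdot(1-\chi)(t^{2\varsigma}|\xi|)$. Then $t^{1+\varsigma}\HH_0b'$ is
tame. Integrating the equation for $b'^wu_\sigma$ over $[0,t]$ gives
\[
 \|b'^wu_\sigma(t)\|_2\lesssim\|b'^wu_\sigma(0)\|_2+t^{-\varsigma}
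 +\int_0^t\sup_{|x|\ge t^{1-\varsigma}/2}\rho(s,x)\,ds .
\]
This tends to zero by \eqref{eq:rho}.
\item In what is left, $x\cdot\omega\le2t^{1-3\varsigma}\le|x|/2$ and
$t^{-2\varsigma}\le|\xi|\le2t^{2\nu}$. There are $O(\log^2t)$ dyadic pieces.
By Proposition~\ref{prop:in} with $\vartheta=1$, each is
$O(t^{-2c(1-\varsigma)+2\varsigma})$. \qedhere
\end{enumerate}
\end{proof}

\end{document}
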